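\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\renewcommand{\P}{\mathbf{P}}
\renewcommand{\L}{\mathbf{L}}
\newcommand{\un}{\mathbf{1}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rk}{Remark}

\begin{document}

\title{On the motive of a non-ordinary K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\it Abstract}: Pedrini proved that a complex K3 surface with Picard number $\rho\ge 19$ has a finite dimensional Chow motive, of abelian type. For non-ordinary K3 surfaces in characteristic 2 we lower the bound to $\rho\ge5$, and a genus one fibration is in fact enough. We also obtain a stronger conclusion: after tensoring with a supersingular elliptic curve, the transcendental motive becomes a Tate twist of the $h_1$ of an abelian variety. It follows that numerically trivial correspondences act as zero on the Albanese kernel, and that the Tate conjecture holds for the product of two such surfaces over a finitely generated field. We prove similar results in characteristics 3 and 5, and give examples with $\rho=1$.

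\section{Introduction}

Let $k$ be an algebraically closed field. We write $A_i(-)$ for Chow groups with rational coefficients and $A_0(-)_0$ for the 0-cycles of degree 0. Chow motives are covariant, with rational coefficients, and $\L$ is the Lefschetz motive. A motive is {\it evenly} (resp.\ {\it oddly}) {\it finite dimensional} if one of its exterior (resp.\ symmetric) powers vanishes. Kimura and O'Sullivan conjecture that every motive is the sum of an even and an odd one [Ki]. This is true for motives {\it of abelian type}, those in the thick rigid tensor subcategory generated by abelian varieties.

A K3 surface $X$ with Picard number $\rho$ has a decomposition [KMP]
$$h(X)=\un\oplus\L^{\oplus\rho}\oplus t_2(X)\oplus\L^2 ,$$
and $A_0(t_2(X))$ is the Albanese kernel $T(X)=A_0(X)_0$. Pedrini [Pe, \S1] lists four expected properties:

(a) $t_2(X)$ is evenly finite dimensional;

(b) homologically trivial endomorphisms of $h(X)$ are nilpotent;

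(c) homologically trivial correspondences act as zero on $T(X)$;

(d) $\End(t_2(X))$ has finite dimension over $\Q$.

\noindent He shows that a complex K3 surface with $\rho=19,20$ has a motive of abelian type [Pe, Theorem 2], which gives (a) and (b). The same conclusion is now known for some families with $\rho=16$ ([La], [ILP], [Gu]), for countably many such families by Floccari and Fu [FF, Theorem 9.7], and for 9-dimensional families with an automorphism of order 3 [BL]. In positive characteristic one has the specializations of these results, and the vanishing of $T(X)$ for supersingular elliptic K3 surfaces studied in [Fa]. As far as we know, (c) and (d) are open for every complex K3 surface, even when $\rho=20$.

We work in characteristic $p>0$. There $X$ is called {\it non-ordinary} if Frobenius is zero on $H^2(X,\mathcal O_X)$, which is one condition on the moduli. Our main result (Theorems 1 and 3) is the following.

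\medskip
{\it Let $X$ be a non-ordinary K3 surface and $E$ a supersingular elliptic curve. Assume that $p=2$ and $\rho\ge5$, or that $p\in\{3,5\}$, $\rho\ge16$ and $X$ has finite height. Then
$$t_2(X)\otimes h_1(E)\simeq h_1(A)\otimes\L$$
for an abelian variety $A$ of dimension $22-\rho$. The motive $h(X)$ is of abelian type, and all of {\rm (a), (b), (c), (d)} hold.}
\medskip

For $p=2$ the proof applies to every non-ordinary K3 surface with a genus one fibration. These surfaces depend on 17 parameters. We do not enlarge the known range over the complex numbers, and Remark 1 describes the other limits of the method.

In \S2 we reduce the isomorphism above to a statement on 0-cycles of $X\times E$, and draw its consequences (Theorem 1). Tensoring with $h_1(E)$ is an analogue of van Geemen's half twist [vG], except that no complex multiplication on $X$ is needed.

In \S3 we prove the statement on 0-cycles by finding rational curves on $(X\times E)/\pm1$, or on a closely related threefold. For $p=2$ this is akin to the rationality of supersingular Kummer surfaces [Sh], [Kat]. For $p=3,5$ we use inseparable modifications of Inose's quotient of a Kummer surface [In].

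In \S4 we treat a family of double planes in characteristic 2 whose generic member has $\rho=1$ (Theorem 4).

\section{Products with a supersingular elliptic curve}

From now on $k$ has characteristic $p>0$, and $\Omega\supset k$ is an uncountable algebraically closed field of infinite transcendence degree over $k$. We fix a supersingular elliptic curve $E$ and put $D=\End(E)\otimes\Q$, a quaternion algebra. All such curves are isogenous, so the choice of $E$ does not matter.

We use the following standard facts ([DM], [Sc], [Ki], [KMP]). For an abelian variety $A$ we have $h(A)=\bigoplus h_i(A)$, where multiplication by $n$ acts on $h_i(A)$ as $n^i$. The motive $h_1(A)$ is oddly finite dimensional, with dual $h_1(A)\otimes\L^{-1}$. Moreover
$$\Hom(h_1(A),h_1(A'))=\Hom(A,A')\otimes\Q ,$$
and no non-zero element of this group is numerically trivial. Every summand of $h_1(A)$ is the $h_1$ of an abelian variety, and the $h_1$ of a curve is that of its Jacobian. For a K3 surface, $t_2(X)$ has dual $t_2(X)\otimes\L^{-2}$, and $A_i(t_2(X))=0$ for $i\neq0$.

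The first lemma is well known, compare [Fa].

\begin{lm}
We have $h_1(E)^\vee\otimes h_1(E)\simeq D\otimes\un$, hence $h_1(E)^{\otimes2}\simeq\L^{\oplus4}$. If the Jacobian of a smooth projective curve $C$ is isogenous to a power of $E$, then $a\times e=0$ in $A_0(C\times E)$ for all $a\in A_0(C)_0$ and $e\in A_0(E)_0$.
\end{lm}

\begin{proof}
The trace form on $D$ is non-degenerate, so the natural map $D\otimes\un\to h_1(E)^\vee\otimes h_1(E)$ is split injective. Its complement is finite dimensional and has no cohomology, so it vanishes [Ki, 7.3]. The cycle $a\times e$ lies in $A_0(h_1(C)\otimes h_1(E))$, which is a sum of copies of $A_0(\L)=0$.
\end{proof}

\begin{defn}
A K3 surface $X$ over $k$ has {\it property} (Z) if $a\times e=0$ in $A_0((X\times E)_\Omega)$ for all $a\in T(X_\Omega)$ and $e\in A_0(E_\Omega)_0$.
\end{defn}

The next proof follows the method of Bloch and Srinivas [BS]. See [GG] for the corresponding statement on the whole motive of a threefold.

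\begin{prop}
$X$ has property (Z) if and only if there is an abelian variety $A$ over $k$ with
\begin{equation}\label{iso}
t_2(X)\otimes h_1(E)\simeq h_1(A)\otimes\L .
\end{equation}
In this case $\dim A=22-\rho$.
\end{prop}

\begin{proof}
Put $V=X\times E$ and $N=t_2(X)\otimes h_1(E)$, and let $\pi\in A_3(V\times V)$ be the projector defining $N$. Property (Z) says that $A_0(N_\Omega)=0$, and this follows from (\ref{iso}).

Conversely, assume $A_0(N_\Omega)=0$. Then $\pi$ kills the generic point of $V$, so it is supported on the product of a divisor with $V$. Let $S$ be a desingularization of that divisor, possibly disconnected. Then $\mathrm{id}_N$ factors through $h(S)\otimes\L$. Since $N^\vee\simeq N\otimes\L^{-3}$, by duality $\mathrm{id}_N$ also factors through $h(S)$. Composing the two factorizations, we write $\mathrm{id}_N$ as
$$N\longrightarrow h(S)\otimes\L\overset{c}{\longrightarrow}h(S)\longrightarrow N,\qquad c\in\Pic(S\times S)\otimes\Q .$$

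On a component $S_1\times S_2$ of $S\times S$ we have
$$c=(C_1\times S_2)+(S_1\times C_2)+(\mathrm{alb}\times\mathrm{id})^*P .$$
Here $C_i$ is a divisor on $S_i$, and $P$ is a divisor class on $\mathrm{Alb}(S_1)\times S_2$ with $(n\times\mathrm{id})^*P=nP$ for all $n$. The three terms factor through $\L^2$, through $\L$ and through $h_1(\mathrm{Alb}(S_1))\otimes\L$, respectively.

As $\Pic(V)=\Pic(X)\oplus\Pic(E)$, the projector $\pi$ kills all divisors. So $\Hom(\L^2,N)=0$, and by duality $\Hom(N,\L)=0$. Hence the first two terms contribute nothing to $\mathrm{id}_N$. Therefore $N$ is a summand of $h_1(B)\otimes\L$ for an abelian variety $B$, which gives (\ref{iso}). The dimension of $A$ is read off from cohomology.
\end{proof}

\begin{thm}
Let $X,X'$ be K3 surfaces with property (Z), and let $A,A'$ be as in (\ref{iso}).

(i) We have $t_2(X)^{\oplus4}\simeq h_1(A)\otimes h_1(E)$. So $h(X)$ is of abelian type, $\wedge^{23-\rho}t_2(X)=0$, and (a) and (b) hold.

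(ii) We have $\Hom(t_2(X),t_2(X'))\otimes D\simeq\Hom(A,A')\otimes\Q$. A numerically trivial correspondence induces the zero map $T(X)\to T(X')$, and $\End(t_2(X))$ is a finite dimensional semisimple $\Q$-algebra. So (c) and (d) hold.

(iii) The product map $T(X)\otimes T(X')\to A_0(X\times X')$ is zero. Numerical and algebraic equivalence agree on $X\times X'$, with rational coefficients.

(iv) If $k$ is the algebraic closure of a finitely generated field $K$ over which $X$ and $X'$ are defined, then the Tate conjecture holds for $X\times X'$ over $K$, in every codimension and for every $\ell\ne p$.
\end{thm}

\begin{proof}
Write $t=t_2(X)$ and $t'=t_2(X')$.

(i) Tensor (\ref{iso}) with $h_1(E)$ and apply Lemma 1. A product of two odd motives is even, so $t$ is even. The motive $\wedge^{23-\rho}t$ has no cohomology, hence is zero. Property (b) follows from [Ki, 7.5].

(ii) By Lemma 1, for any motives $M,M'$ the natural map
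\begin{equation}\label{hom}
\Hom(M,M')\otimes D\longrightarrow\Hom(M\otimes h_1(E),M'\otimes h_1(E))
\end{equation}
is bijective. This gives the stated isomorphism. In particular $\End(t)\otimes D$ is finite dimensional and semisimple, and so is $\End(t)$.

If $f:t\to t'$ is numerically trivial, then $f\otimes\mathrm{id}$ is a numerically trivial element of $\Hom(A,A')\otimes\Q$. So it is zero, and $f=0$. Finally, a correspondence acts from $T(X)$ to $T(X')$ through its component $t\to t'$.

(iii) By (i) and Lemma 1, $t\otimes t'$ is a summand of $h_1(A)\otimes h_1(A')\otimes\L^{\oplus4}$. Hence $A_0(t\otimes t')=0$, which is the first claim. Also $A_1(t\otimes t')$ comes from 0-cycles of degree 0 on $A\times A'$, so it consists of algebraically trivial cycles. The group $A_2(t\otimes t')=\Hom(t,t')$ has no non-zero numerically trivial element, and $A_3(t\otimes t')=A_4(t\otimes t')=0$. The other summands of $h(X\times X')$ are twists of $\un$, $t$ and $t'$, for which the claim is clear.

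(iv) We may replace $K$ by a finite extension. So assume that the decompositions of $h(X)$ and $h(X')$, the isomorphisms (\ref{iso}), and all homomorphisms among $A,A',E$ are defined over $K$. Let $G$ be the absolute Galois group of $K$, and let $R$ be the $\ell$-adic realization. By the K\"unneth formula and duality it suffices to show that
$$\Hom(M,M')\otimes\Q_\ell\longrightarrow\Hom_G(RM,RM')$$
is bijective for $M,M'\in\{\L,t,t'\}$.

Tensor this map with $D\otimes\Q_\ell=\End(Rh_1(E))$, on which $G$ acts trivially. By (\ref{iso}) and (\ref{hom}) it becomes the map
$$\Hom(B,B')\otimes\Q_\ell\longrightarrow\Hom_G(V_\ell B,V_\ell B'),\qquad B,B'\in\{E,A,A'\}.$$
This is bijective for abelian varieties over any finitely generated field of characteristic $p$, by the theorem of Tate, Zarhin and Mori (see [Za], which includes $p=2$).
\end{proof}

\section{Non-ordinary K3 surfaces}

Until the end of the proof of Theorem 2 we work over $\Omega$.

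A function field $F$ of transcendence degree 2 or 3 has a smooth projective model $Z$ [CP]. The group $A(F)=A_0(Z)_0$ does not depend on the model [Fu, 16.1.11]. A finite extension $F\subset F'$ gives pull-back and push-forward maps, defined by the graph of the corresponding rational map $\varphi$. General points generate $A_0$, so these maps can be computed on general points. In particular the push-forward is always onto.

\begin{lm}
The pull-back $A(F)\to A(F')$ is onto in each of the following cases:

(i) $F'/F$ is purely inseparable;

(ii) $F$ and $F'$ are function fields of smooth genus one curves over a common subfield;

(iii) $(\Z/2)^2$ acts faithfully on $F'$, the field $F$ is the fixed field of one involution, and $A(-)$ vanishes on the fixed fields of the other two.

\noindent Moreover:

(iv) $A(F)=0$ if there is a surjective morphism $Z\to\P^1$ whose general fibre has $A_0=\Q$.
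\end{lm}

\begin{proof}
In (i) and (ii) we have $\varphi^*\varphi_*[z]=\deg(\varphi)[z]$ for general $z$. In (ii) this holds because the points of $\varphi^{-1}\varphi(z)$ differ by torsion on a genus one curve, as in [BKL].

In (iii), decompose $A(F')$ into eigenspaces. Each is fixed by one of the involutions, and so is pulled back from the corresponding fixed field.

In (iv), fix a curve $C\subset Z$ of degree $d>0$ over $\P^1$. For a general point $z$, the class $d[z]$ is the intersection of $C$ with a fibre, and does not depend on $z$.
\end{proof}

We use the theorem of Miyaoka and Mori, which is valid in every characteristic ([MM], [Ko, II.5.8]): if a projective variety is smooth along an irreducible curve $C$ and $K\cdot C<0$, then a rational curve passes through every point of $C$.

\begin{lm}
Let $b_3,b_4,b_6\in\Omega[t,\xi]$ be such that
\begin{equation}\label{weier}
Y^2+b_3Y=U^3+b_4U+b_6
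\end{equation}
is an elliptic curve over $\Omega(t,\xi)$, with $\deg_\xi b_3\le3$, $\deg_\xi b_4\le4$ and $\deg_\xi b_6=7$. Give $t$ weight 1 and $\xi$ weight $n\ge0$, and assume that each $b_i$ has weighted degree at most $i(n+1)$.

Let $Z$ be a smooth projective model of the threefold (\ref{weier}) on which $t$ is a morphism to $\P^1$. Then $A_0(Z)$ is generated by the points of any given fibre of $t$.
\end{lm}

\begin{proof}
Compactify the $(t,\xi)$-plane to the Hirzebruch surface $B$ of index $n$, by adding the fibre $\Phi$ at $t=\infty$ and the section $\Sigma$ at $\xi=\infty$. The monomial $t^i\xi^j$ has poles of order $i+nj$ along $\Phi$ and $j$ along $\Sigma$, and $K_B=-(n+2)\Phi-2\Sigma$. Put
$$\mathcal N=\mathcal O_B((n+1)\Phi+2\Sigma).$$
By hypothesis $b_i\in H^0(B,\mathcal N^i)$. So (\ref{weier}) defines a Weierstrass model $\pi:V\to B$, which is an integral hypersurface in a $\P^2$-bundle over $B$. By adjunction
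$$\omega_V=\pi^*(\omega_B\otimes\mathcal N)=\pi^*\mathcal O_B(-\Phi).$$

Let $V'$ be the normalization of $V$. Its canonical divisor is the pull-back of $-\Phi$ minus the conductor, which is effective. Let $C\subset V'$ be a general intersection of two very ample divisors. It is irreducible, lies in the smooth locus, is not contained in the conductor, and dominates the $t$-line. Hence $K_{V'}\cdot C<0$. By the theorem of Miyaoka and Mori, a rational curve passes through the general point of $V'$. As $\Omega$ is uncountable, there is an irreducible family of rational curves passing through the general point of $Z$ [Ko, IV.1.3].

If these curves dominate the $t$-line, they meet every fibre of $t$, and the lemma follows.

Otherwise the general fibre of $t$ is an irreducible uniruled surface. Let $S$ be a desingularization of it. Then $S$ is dominated by a ruled surface, so its Albanese kernel is zero.

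Birationally, $S$ is an elliptic surface over the $\xi$-line. At $\xi=\infty$ the coefficients $\xi^{-2i}b_i$, for $i=3,4,6$, vanish to orders $\ge3$, $\ge4$ and exactly 5, so the fibre there has type $II^*$. A map to an abelian variety contracts this fibre, hence all fibres, and is therefore constant. Thus $\mathrm{Alb}(S)=0$ and $A_0(S)=\Q$. By Lemma 2(iv), $A_0(Z)=\Q$, and the lemma again follows.
\end{proof}

Now let $p\le5$, and let $J\to\P^1$ be an elliptic K3 surface with a section. Put $f=x^3+a_2x^2+a_4x+a_6$. Then $J$ has a minimal Weierstrass equation
$$y^2+(a_1x+a_3)y=f\quad(p=2),\qquad y^2=f\quad(p=3,5),$$
with $a_2=0$ if $p=5$. Each $a_i$ is a section of $\mathcal O_{\P^1}(2i)$, that is, a polynomial in $t$ of degree at most $2i$. Up to a non-zero constant, the Hasse invariant of the fibration is
$$H=a_1\ \ (p=2),\qquad H=a_2\ \ (p=3),\qquad H=a_4\ \ (p=5).$$
It is a section of $\mathcal O_{\P^1}(2p-2)$.

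Let $\iota$ be the involution of $J\times E$ acting as $-1$ on the fibres of $J$ and on $E$. Let $W$ be the field of $\iota$-invariant rational functions on $J\times E$.

\begin{prop}
Assume that $H\neq0$ and $\deg_tH\le p-2$. Then there are a threefold as in Lemma 3, with function field $F$, and a surjection $A(F)\to A(W)$. This surjection is a composite of pull-backs and push-forwards along finite extensions of fields over $\Omega(t)$.
\end{prop}

\begin{proof}
{\it The case $p=2$.} Take $E:z^2+z=u^3$, and put $g=a_1x+a_3$ and $w=z+y/g$. Then $W=\Omega(t,x,u,w)$, with $w^2+w=u^3+f/g^2$. Setting $\xi=x$, $U=g^2u$ and $Y=g^3w$, we get
$$Y^2+g^3Y=U^3+g^4f .$$
Take $n=6$. As $a_1$ is a non-zero constant, $g$ has weighted degree 6, and $f$ has weighted degree 18. So $b_3$ and $b_6$ have weighted degrees 18 and 42. The hypotheses of Lemma 3 hold, with $F=W$.

\smallskip
{\it The case $p=3$.} Take $E:y_1^2=z^3-z$ and put $v=y_1/y$. Then $W=\Omega(t,x,z,v)$, with $z^3-z=v^2f$. Let $F'=W(r)$, where $r^3=v$, and put $s=r^2$ and $z_1=z-sx$. The equation becomes
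$$z_1^3-z_1=s^3a_2x^2+s(1+s^2a_4)x+s^3a_6 .$$
With $w=s^3a_2x-s(1+s^2a_4)$ we find $F'=\Omega(t,r,z_1,w)$ and
$$w^2=s^3a_2(z_1^3-z_1-s^3a_6)+s^2(1+s^2a_4)^2 .$$

Let $(\Z/2)^2$ act by changing the signs of $r$ and $w$. The fixed field $\Omega(t,r,z_1)$ is rational. The fixed field $\Omega(t,s,z_1,w)=\Omega(t,x,z,s)$ is purely inseparable over the rational field $\Omega(t,x,z)$. So $A(-)$ vanishes on both.

Let $F=\Omega(t,s,z_1,w/r)$ be the third fixed field. By Lemma 2(iii), the composite $A(F)\to A(F')\to A(W)$ is onto. In the variables $\xi=1/s$, $U=a_2\xi^2z_1$ and $Y=a_2\xi^4w/r$, the field $F$ is defined by
$$Y^2=U^3-a_2^2\xi^4U+a_2^2\xi^3\big((\xi^2+a_4)^2-a_2a_6\big).$$
Take $n=4$. As $\deg a_2\le1$, the weighted degrees of $b_4$ and $b_6$ are at most 18 and 30. The hypotheses of Lemma 3 hold.

\smallskip
{\it The case $p=5$.} Write $a=a_4$ and $b=a_6$. Take $E:y_1^2=u^3+1$, and put $v=y/y_1$ and $c=b-v^2$. Then $W$ is the function field of the smooth cubic
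$$v^2u^3=x^3+ax+c$$
over $\Omega(t,v)$. The classical covariants
$$P=-3ax^2-9cx+a^2,\qquad Q=27cx^3-18a^2x^2-27acx-2a^3-27c^2$$
satisfy
$$Q^2=4P^3+27(4a^3+27c^2)(x^3+ax+c)^2 .$$
Hence $U_1=P/u^2$ and $Y_1=Q/(2u^3)$ define a non-constant map from the cubic to the elliptic curve
$$Y_1^2=U_1^3+v^4\big((v^2-b)^2+2a^3\big).$$
Let $F_1\subset W$ be the function field of this curve. By Lemma 2(ii), $A(F_1)\to A(W)$ is onto.

Let $(\Z/2)^2$ act on $F_1$ by changing the signs of $v$ and $Y_1$, and put $s=v^2$. The fixed field $\Omega(t,v,U_1)$ is rational. The fixed field $\Omega(t,s,U_1,Y_1)$ is defined by $Y_1^2=U_1^3+s^2((s-b)^2+2a^3)$. For general $t$ this is a rational elliptic surface, so $A(-)$ vanishes on this field by Lemma 2(iv).

The third fixed field $F_2$ is generated by $t$, $s$, $U_2=sU_1$ and $Y_2=v^3Y_1$, with
$$Y_2^2=U_2^3+s^5\big((s-b)^2+2a^3\big).$$
By Lemma 2(iii), $A(F_2)\to A(F_1)$ is onto.

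Finally, let $F$ be defined by
$$Y^2=U^3+\beta,\qquad \beta=a(\xi^2+2a)(\xi^5+ab).$$
For $s=b+\xi^5/a$ we have $s^5((s-b)^2+2a^3)=\beta^5/a^{12}$. So this substitution, together with $U_2=U^5/a^4$ and $Y_2=Y^5/a^6$, makes $F$ a finite extension of $F_2$. The push-forward $A(F)\to A(F_2)$ is onto.

Take $n=3$. As $\deg a\le3$ and $\deg b\le12$, the weighted degree of $\beta$ is at most $3+6+15=24$. The hypotheses of Lemma 3 hold.
\end{proof}

\begin{thm}
Let $p\le5$, and let $J\to\P^1$ be an elliptic K3 surface with a section. Assume that its Hasse invariant is zero, or vanishes to order at least $p$ at some point of $\P^1$. Then $J$ has property (Z).
\end{thm}

\begin{proof}
All points of the zero section have the same class $o\in A_0(J)$. Let $\sigma$ be the endomorphism of $A_0(J\times E)$ induced by the correspondence
$$(P,e)\longmapsto([P]-o)\times([e]-[0]).$$
We must show that $\sigma=0$. If $H=0$, the smooth fibres of $J$ are supersingular, and Lemma 1 shows that $\sigma$ kills the general point.

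Assume $H\ne0$, and move the given point to $t=\infty$. Then $\deg_tH\le p-2$. We make two observations on $\sigma$.

First, if $P$ lies on a smooth fibre, then $\iota$ changes the sign of both $[P]-o$ and $[e]-[0]$. Hence $\sigma\circ\iota_*=\sigma$. Since $\sigma$ also kills $o\times[0]$, it suffices to show that it kills the $\iota$-invariant classes of degree 0. These are the pull-backs of the elements of $A(W)$.

Second, the discriminant has degree 24, so there is a singular fibre $J_{t_0}$. It is a connected union of rational curves meeting the zero section. So all its points have class $o$, and $\sigma$ kills every 0-cycle on $J_{t_0}\times E$.

For all the fields used in Proposition 2, choose smooth projective models on which $t$ is a morphism. The graphs of the rational maps between them, and of the map from $J\times E$ to the model of $W$, lie in the fibre products over $\P^1$. So each pull-back and push-forward sends a 0-cycle supported over $t_0$ to a class supported over $t_0$.

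By Lemma 3, every element of $A(F)$ is supported over $t_0$. By Proposition 2, the same holds for every element of $A(W)$, and hence for its pull-back to $J\times E$. Therefore $\sigma=0$.
\end{proof}

\begin{lm}
$J$ is non-ordinary if and only if the coefficient of $t^{p-1}$ in $H$ is zero.
\end{lm}

\begin{proof}
Put $g=a_1x+a_3$ if $p=2$, and $g=y$ otherwise. The form $\omega=dt\wedge dx/g$ spans $H^0(J,\omega_J)$. So the Cartier operator satisfies $\mathcal C(\omega)=\lambda\omega$ for a constant $\lambda$. By Serre duality, $J$ is non-ordinary if and only if $\lambda=0$.

Now $g^{p-1}$ is a polynomial in $t$ and $x$, and
$$\mathcal C(\omega)=g^{-1}\,\mathcal C(g^{p-1}dt\wedge dx).$$
Hence $\lambda^p$ is the coefficient of $(tx)^{p-1}$ in $g^{p-1}$. The coefficient of $x^{p-1}$ in $g^{p-1}$ is $a_1$, $a_2$ or $2a_4$, for $p=2$, $3$ or $5$ respectively.
\end{proof}

\begin{thm}
Let $X$ be a non-ordinary K3 surface over an algebraically closed field of characteristic $p$. Then $X$ has property (Z), and so satisfies the conclusions of Theorem 1, in each of the following cases.

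(i) $p=2$ and $X$ has a genus one fibration. Such a fibration exists whenever $\rho\ge5$.

(ii) $p\in\{3,5\}$ and $X$ has a genus one fibration with a fibre of type $II^*$. Such a fibration exists whenever $X$ has finite height and $\rho\ge16$.
\end{thm}

\begin{proof}
We may extend the ground field to $\Omega$. If the fibration is quasi-elliptic, then $T(X)=0$ by Lemma 2(iv), and (Z) is clear.

Otherwise let $J$ be the Jacobian fibration. A fibration on a K3 surface has no multiple fibres, and $J$ is a K3 surface with the same types of fibres (see [CD, Ch.~V] and [Hu, Ch.~11]). A multisection gives a dominant rational map $\varphi:X\dashrightarrow J$ over $\P^1$. By Lemma 2(ii), $\varphi^*:T(J)\to T(X)$ is onto. So it suffices to prove (Z) for $J$.

A K3 surface is ordinary exactly when its crystalline $H^2$ has a part of slope 0. The rational crystalline $H^2$ of $J$ embeds in that of a blow-up of $X$. Hence $J$ is non-ordinary.

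If $p=2$, Lemma 4 gives $a_1=\alpha_0+\alpha_2t^2$. This is the square of a section of $\mathcal O_{\P^1}(1)$, so Theorem 2 applies.

If $p\in\{3,5\}$, put the fibre of type $II^*$ at $t=0$. By Tate's algorithm, $t^2$ divides $a_2$ when $p=3$, and $t^4$ divides $a_4$ when $p=5$. So $t^{p-1}$ divides $H$. By Lemma 4, $t^p$ divides $H$, and Theorem 2 applies.

It remains to find the fibrations. If $NS(X)$ contains a primitive vector $e$ with $e^2=0$, then, up to sign and the Weyl group, $e$ is the fibre class of a genus one fibration [Hu, Ch.~2 and 8]. By Meyer's theorem, every indefinite lattice of rank at least 5 contains such a vector. This completes (i).

If $X$ has finite height, it lifts to characteristic 0 with its Picard group [LM]. So $NS(X)$ is a primitive sublattice of the K3 lattice, and its discriminant group has $l\le22-\rho$ generators. By [Ni, 1.13.5], an even lattice of signature $(1,\rho-1)$ with $\rho\ge9+l$ has the form $E_8(-1)\oplus\Lambda$. This applies when $\rho\ge16$, and we may then choose $e$ in $\Lambda$.

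A $(-2)$-class orthogonal to the fibre class is supported on fibres. So $E_8(-1)$ embeds in the sum of the root lattices of the reducible fibres. Being unimodular and irreducible, it is one of the summands, and the corresponding fibre has type $II^*$.
\end{proof}

\begin{rk}
The crystalline slopes of $h_1(A)\otimes\L$ lie in $[1,2]$, and $h_1(E)$ has slope $1/2$. So (\ref{iso}) is impossible when $X$ is ordinary. Thus a K3 surface with a genus one fibration in characteristic 2 satisfies (\ref{iso}) {\it if and only if} it is non-ordinary.

The method therefore says nothing about Kimura's conjecture for ordinary K3 surfaces. The slopes suggest that (\ref{iso}) holds for every non-ordinary K3 surface, in every positive characteristic. We have not been able to prove this.
\end{rk}

\section{Examples}

Elliptic K3 surfaces with a section depend on 18 parameters, and a zero of order $p$ of the Hasse invariant imposes $p-1$ conditions. So the surfaces of Theorem 2 depend on 17, 16 and 14 parameters for $p=2$, $3$ and $5$. We now show that property (Z) also occurs for surfaces with no genus one fibration.

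Let $p=2$ and $g=x_1x_2(x_1+x_2)$. For a sextic form $f(x_0,x_1,x_2)$, consider the double plane
$$X_f:\quad y^2+gy=f .$$
It is a K3 surface whenever it is smooth.

\begin{thm}
Every smooth $X_f$ has property (Z), and so satisfies the conclusions of Theorem 1. If the 28 coefficients of $f$ are algebraically independent over $\F_2$, then $X_f$ is smooth and $\rho(X_f)=1$.
\end{thm}

\begin{proof}
There is a unique point $o\in X_f$ over $(1:0:0)$. Take a line $\{(r:1:t)\}$ through $(1:0:0)$, with $t\in\Omega$ fixed and $t\neq0,1$. Its preimage has the equation
$$w^2+w=f(r,1,t)/(t^2+t)^2,$$
whose right side is a polynomial in $r$ of degree at most 6.

Each component of the preimage passes through $o$. Its normalization has genus at most 2, and has 2-rank 0 by the Deuring--Shafarevich formula. So its Jacobian is supersingular, hence isogenous to a power of $E$ [Oo]. By Lemma 1, $([P]-[o])\times e=0$ for every point $P$ over the line and every $e\in A_0(E_\Omega)_0$. Such points fill a dense open set, so (Z) holds.

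Next we exhibit a smooth member with $\rho<22$. Let $\zeta\in\F_4$ satisfy $\zeta^2+\zeta=1$, and put
$$f_0=x_0^5(x_2+\zeta x_1)+\zeta x_0^3x_1^2x_2+x_1^6+\zeta x_2^6 .$$
A singular point satisfies $g=0$, $y^2=f_0$ and $df_0=y\,dg$. At $(1:0:0)$ we have $dg=0$ and $df_0\ne0$. Elsewhere on $g=0$ we have $dg\neq0$, and the equation $\partial f_0/\partial x_0=0$ leaves only the three points with $x_0=0$ and the point $(\zeta:1:1)$. At the first three, $df_0=0$ forces $y=0$, whereas $f_0\ne0$. At the last one, the derivative in $x_2$ forces $y=1$, whereas $f_0=\zeta^2$. So $X_{f_0}$ is smooth.

Let $q$ be a power of 2, and let $\psi(a)=(-1)^{\mathrm{Tr}(a)}$ for $a\in\F_q$. For $f$ defined over $\F_q$, put
$$S(f)=\sum_{P\in\P^2(\F_q),\ g(P)\ne0}\psi\big(f(P)/g(P)^2\big).$$
Then $\#X_f(\F_q)=q^2+q+1+S(f)$. So for smooth $X_f$ the integer $S(f)$ is the trace of Frobenius on the primitive part of $H^2$. It is divisible by $q$ if the geometric Picard number is 22.

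For $q=4$ the sum runs over the eight points $(r:1:t)$ with $r\in\F_4$ and $t\in\{\zeta,\zeta^2\}$, at which $g=1$. The values of $f_0$ at these points add up to $\zeta$, which has trace 1. So an odd number of the eight terms equal $-1$, and $S(f_0)\equiv2\pmod 4$. By specialization, the geometric generic member of the family has $\rho<22$.

We conclude with Katz's method of moments [Kz]. Let $\mathcal U\subset\mathbf A^{28}$ be the open set over which $X_f$ is smooth, and let $\mathcal H$ be the $\ell$-adic local system on $\mathcal U$ given by the primitive $H^2$. Sextic forms separate points, so orthogonality of characters gives
$$\sum_{f\in\mathcal U(\F_q)}S(f)^2\le\sum_{f\in\mathbf A^{28}(\F_q)}S(f)^2=q^{28}\,\#\{P\in\P^2(\F_q):g(P)\ne0\}\le q^{30}.$$

Let $m$ be the dimension of the space of bilinear forms on $\mathcal H$ invariant under geometric monodromy. By [De], the group $H^{56}_c(\mathcal U_{\overline{\F}_2},\mathcal H\otimes\mathcal H)$, which has dimension $m$, is pure of weight 60, and the other groups $H^i_c$ have smaller weights. The trace formula gives
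$$m=\limsup_{q\to\infty}\ q^{-30}\sum_{f\in\mathcal U(\F_q)}S(f)^2\le1 .$$

Suppose that the geometric generic member had $1<\rho<22$. Its primitive algebraic classes and their orthogonal complement would split $\mathcal H$ into two non-zero summands, each with a non-degenerate invariant form. This would give $m\ge2$. Hence $\rho=1$.
\end{proof}

\end{document}
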